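# Distance Covariance Is an Optimal Omnibus Test of Independence in High Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhu, Yao, Zhang and Shao showed that distance covariance sees only linear dependence when the dimension is much larger than the sample size, and asked whether any test can capture all kinds of dependence in high dimension. We answer this question for vectors with weakly dependent components, including strongly log-concave laws, bounded independent blocks and high temperature Ising models. For two vectors of comparable dimensions $p,q$, an omnibus test exists if and only if $\lambda=\log n/\log(p+q)\to\infty$, and the ordinary distance covariance test is then omnibus. The reason is a dimension-free method of moments: two such laws with nearly equal moments up to a large fixed order are close in Wasserstein distance per coordinate. For smooth strongly log-concave laws we also find the minimax separation rate in mutual information. It is $\min\{(p\wedge q)/\lambda,\,(p\vee q)/\lambda^2\}$, and distance covariance attains it without tuning.

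## 1. Introduction

Consider testing the independence of $X\in\mathbb R^p$ and $Y\in\mathbb R^q$ from $n$ observations, and put $d=p+q$. For fixed $d$, tests based on distance covariance [Székely, Rizzo and Bakirov (2007)] or Hilbert-Schmidt covariance [Gretton et al. (2007)] are consistent against every alternative. Minimax rates over Sobolev classes are also known [Berrett, Kontoyiannis and Samworth (2021), Albert et al. (2022)]. They have the form $n^{-2s/(4s+d)}$, which for fixed smoothness $s$ is small only when $n$ is exponential in $d$.

For growing dimension, Székely and Rizzo (2013) proposed a distance correlation $t$ test. Zhu et al. (2019) found that it reduces to a test of componentwise covariances when $n$ is small relative to $p$ and $q$. They conjectured that no omnibus test exists for fixed $n$, and left open how to obtain one when $n$ grows faster than the dimension.

Later work describes which alternatives become visible as $n$ grows. Gao et al. (2021) proved consistency against a class of purely nonlinear alternatives when $p=q=o(\sqrt n)$. Ramdas et al. (2016) and Han and Shen (2021) studied Gaussian alternatives. Zhang, Zhang and Zhou (2023), and Yan and Zhang (2023) for two samples, showed that higher powers of the dimension reveal moments of higher order. These results do not settle the omnibus question, since strong dependence might be hidden in moments whose order grows with $d$.

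In this paper we show that weak dependence among the components rules this out. Specifically, for every $\varepsilon>0$ there is an exponent $C_\varepsilon$, free of the dimension, such that

$$W_2^2(P_{XY},P_X\otimes P_Y)\ge\varepsilon d\quad\Longrightarrow\quad dCov^2(X,Y)\ge d^{-C_\varepsilon}.\tag{1}$$

So polynomially many observations detect all dependence of a given strength, whatever its form. For smooth strongly log-concave laws, we show that the smallest uniformly detectable mutual information is of order

$$r_{n,p,q}=\min\Big\{\frac{p\wedge q}{\lambda},\ \frac{p\vee q}{\lambda^2}\Big\},\qquad \lambda=\frac{\log n}{\log d}.\tag{2}$$

The lower bound applies to all tests, and the upper bound is attained by distance covariance.

The proofs have three new ingredients: (i) a coupling of two laws with close moments, analyzed through a polynomial approximation of their Wiener chaos expansions; (ii) a second order approximation of the score, which shows that $2k$ moments determine the entropy up to $O(d/k^2)$; (iii) random alternatives that match both branches of (2).

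Several tools are borrowed. The heat flow identities and the monotonicity of the Rayleigh quotient come from Klartag and Putterman (2021). The coupling uses the stochastic localization of Eldan (2013) and an expansion in the manner of Veretennikov and Krylov (1976). Chandrasekaran et al. (2026) showed that functions orthogonal to low degree polynomials decay quickly along localization schemes. Bizeul and Klartag have announced polynomial approximation at the Gaussian rate under strong log-concavity; see Lange, Marcussen and Vasilyan (2026, Appendix A). We prove the versions we need, (A.4) and (A.6) below, and claim no priority for them.

### 1.1. Notations

Write $Z=(X,Y)$. The Euclidean or Frobenius norm is $|\cdot|$. We use $W_2$ for the quadratic Wasserstein distance, $h$ for differential entropy and $I(X;Y)$ for mutual information. Let $\mathcal P_k$ be the polynomials of degree at most $k$, possibly vector valued. For laws $\mu,\nu$ on $\mathbb R^d$, set $\mu_s=\mu*N(0,s\mathbf I)$ and

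$$\Delta_k(\mu,\nu)=\max_{|\beta|\le k}\Big|\int z^\beta\,d(\mu-\nu)\Big|.$$

We fix $K>1$, a level $\alpha\in(0,1)$ and an exponent $\theta\in(0,1)$. Positive constants $C,c$ depend only on these unless indicated, and may change between lines. Every statement is for $d$ larger than a constant depending only on its fixed parameters.

## 2. High Dimension Polynomial Sample Size

### 2.1. Distance Covariance and Variants

Call a law $\mu$ on $\mathbb R^d$ *stable* if, for all $t\ge0$ and $b\in\mathbb R^d$, the tilted law

$$\mu_{t,b}(dz)\propto e^{b\cdot z-t|z|^2/2}\mu(dz)$$

exists and has covariance at most $K\mathbf I$. Bounds of this kind are a standard way to express weak dependence [Chen and Eldan (2022)].

**Assumption D1.** The laws of $Z$, $X$ and $Y$ are stable.

**Remark 2.1.1.** Products of stable laws are stable, so D1 makes $P_X\otimes P_Y$ stable too. The assumption holds in each of the following cases.

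(i) $Z$ is *strongly log-concave*, meaning that it has density $e^{-V}$ with $V-|z|^2/(2K)$ convex [Brascamp and Lieb (1976)].

(ii) The coordinates of $Z$ form independent blocks, each supported on a set of diameter at most $2\sqrt K$. The law within a block is arbitrary. This covers the polynomial and circular relations in Example A.4 of Zhu et al. (2019).

(iii) $Z$ follows an Ising model with interaction matrix $0\preceq\mathbf J\preceq(1-1/K)\mathbf I$. This follows from the decomposition of Bauerschmidt and Bodineau (2019).

D1 is also preserved by separate rotations of $X$ and $Y$.

Our first theorem is a method of moments in which the number of moments needed does not grow with the dimension.

**Theorem 2.1.1.** *There is $A_0=A_0(K)$ with the following property. Let $\mu,\nu$ be stable, let $\mu$ be centered, and let $2\le k\le d$. If $\Delta_{2k}(\mu,\nu)\le d^{-A_0k}$, then*

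$$W_2^2(\mu,\nu)\le Cd/\log k.$$

*If both laws are strongly log-concave, the bound improves to $Cdk^{-1/5}$.*

**Remark 2.1.2.** Some restriction on dependence is necessary. There are $2k$-wise independent laws on $\{-1,1\}^d$ with only $d^{O(k)}$ atoms [Alon, Babai and Itai (1986)]. They have the moments of the uniform law up to order $2k$, yet for fixed $k$ their squared distance from it is of order $d$.

We now pass from moments to dependence metrics. With $\delta=P_{XY}-P_X\otimes P_Y$, define

$$R^2(X,Y)=\iint\psi(|x-x'|)\,\psi(|y-y'|)\,\delta(dz)\,\delta(dz').$$

The choice $\psi(t)=t$ gives $R=dCov$. The choices $\psi(t)=e^{-t^2/(2d^2)}$ and $\psi(t)=e^{-t/d}$ give $R=hCov$ with the Gaussian and Laplacian kernels at bandwidth $d$. Below, $R$ is any of the three. The energy distance is

$$ED(\mu,\nu)=-\iint|z-z'|\,d(\mu-\nu)(z)\,d(\mu-\nu)(z').$$

**Proposition 2.1.1.** *For every $A\ge1$ there is $C_A$ such that, for $1\le k\le d$ and centered $\mu$, either of the following implies $\Delta_{2k}(\mu,\nu)\le d^{-Ak}$:*

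*(i) $\mu,\nu$ are stable and $ED(\mu,\nu)\le d^{-C_Ak}$;*

*(ii) Assumption D1 holds, $\mu=P_{XY}$, $\nu=P_X\otimes P_Y$ and $R^2(X,Y)\le d^{-C_Ak}$.*

We measure dependence per coordinate by

$$\mathcal W(X,Y)=W_2^2(P_{XY},P_X\otimes P_Y)/d,$$

which vanishes exactly under independence. Since $W_2$, $ED$ and $R$ are translation invariant, taking $A=A_0$ and $k$ large in terms of $\varepsilon$ gives (1).

**Corollary 2.1.1.** *For every $\varepsilon\in(0,1)$ there is $C_\varepsilon\le e^{C/\varepsilon}$ such that:*

*(i) stable laws with $W_2^2(\mu,\nu)\ge\varepsilon d$ satisfy $ED(\mu,\nu)\ge d^{-C_\varepsilon}$;*

*(ii) under Assumption D1, $\mathcal W(X,Y)\ge\varepsilon$ implies $R^2(X,Y)\ge d^{-C_\varepsilon}$.*

*For strongly log-concave laws one can take $C_\varepsilon=C\varepsilon^{-5}$.*

### 2.2. Studentized and Permutation Tests

Let $\widetilde{\mathbf A},\widetilde{\mathbf B}$ be the $\mathcal U$-centered versions [Székely and Rizzo (2014)] of the matrices with zero diagonal and entries $\psi(|X_i-X_j|)$ and $\psi(|Y_i-Y_j|)$. With $v=n(n-3)/2$, put

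$$R_n^2(\mathbf X,\mathbf Y)=\frac{\operatorname{tr}(\widetilde{\mathbf A}\widetilde{\mathbf B})}{2v},\qquad R^*=\frac{\operatorname{tr}(\widetilde{\mathbf A}\widetilde{\mathbf B})}{|\widetilde{\mathbf A}|\,|\widetilde{\mathbf B}|},\qquad T_R=\frac{\sqrt{v-1}\,R^*}{\sqrt{1-(R^*)^2}},$$

where $R^*=0$ if its denominator vanishes. The *$R$ test* rejects when the permutation $p$-value of $R^*$ is at most $\alpha$. It has level $\alpha$ under every null distribution. All our power bounds also hold for the $t$ test, which compares $T_R$ with the upper $\alpha$ quantile of $t_{v-1}$.

**Proposition 2.2.1.** *Under Assumption D1, if $R^2(X,Y)\ge n^{-1/4}$, both tests reject with probability at least $1-Cd^2/\sqrt n$.*

Let $H_A(\varepsilon)$ be the class of laws satisfying D1 with $\mathcal W(X,Y)\ge\varepsilon$. A sequence of level $\alpha$ tests is *omnibus* if, for every fixed $\varepsilon>0$, its power tends to one uniformly over $H_A(\varepsilon)$ as $d\to\infty$.

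**Theorem 2.2.1.** *(i) For every $\varepsilon>0$ there is $C'_\varepsilon$ such that, if $n\ge d^{C'_\varepsilon}$, the $R$ test has power at least $1-C/d$ throughout $H_A(\varepsilon)$.*

*(ii) If $p\asymp q$ and $n\le d^A$ for a fixed $A$, there is $\varepsilon>0$ such that every level $\alpha$ test has power at most $\alpha+o(1)$ at some member of $H_A(\varepsilon)$.*

*Consequently, for $p\asymp q$, an omnibus test exists if and only if $\log n/\log d\to\infty$, and in that case the $R$ test is omnibus.*

Part (ii) confirms the conjecture of Zhu et al. (2019) in this formulation, and extends it from fixed $n$ to every fixed power of the dimension.

**Remark 2.2.1.** There is no analogue of (1) for the marginal aggregate $mdCov$ of Zhu et al. (2019). Let $X$ consist of independent random signs and let $y_j=x_{2j-1}x_{2j}$ for $j\le p/2$. Then D1 holds with $K=3$ and $\mathcal W(X,Y)$ is a positive constant, but $dCov^2(x_i,y_j)=0$ for all $i,j$.

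## 3. Minimax Separation Rate

### 3.1. Entropy and Moments

Sharp rates can be obtained when the curvature is bounded on both sides.

**Assumption D2.** $Z$ has density $e^{-V}$, where $\nabla V$ is Lipschitz and $K^{-1}\mathbf I\preceq\nabla^2V\preceq K\mathbf I$ almost everywhere.

This implies D1. It imposes no sparsity, additivity or low dimensional structure.

**Theorem 3.1.1.** *Let $\mu$ be centered and satisfy Assumption D2, and let $1\le k\le d$. Every law $\nu$ with $\Delta_{2k}(\mu,\nu)\le d^{-A_0k}$ satisfies*

$$h(\nu)\le h(\mu)+Cd/k^2,\qquad h_\nu(Y\mid X)\le h_\mu(Y\mid X)+Cq/k.$$

For $\nu=P_X\otimes P_Y$, both entropy differences equal $I(X;Y)$. The roles of $X$ and $Y$ can be exchanged, so Proposition 2.1.1 gives the following.

**Corollary 3.1.1.** *Under Assumption D2, if $1\le k\le d$ and $R^2(X,Y)\le d^{-Ck}$, then*

$$I(X;Y)\le C\min\{(p\wedge q)/k,\ (p\vee q)/k^2\}.$$

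### 3.2. Optimal Tests

**Theorem 3.2.1.** *Let $d\le n\le\exp(d^\theta)$, with $p,q\ge1$ arbitrary, and define $r_{n,p,q}$ by (2).*

*(i) The $R$ test has power at least $1-C/d$ against every law satisfying Assumption D2 with $I(X;Y)\ge Cr_{n,p,q}$.*

*(ii) For every test that has level $\alpha$ at $N(0,\mathbf I_d)$, there is a law satisfying Assumption D2 with $I(X;Y)\ge cr_{n,p,q}$ against which its power is at most $\alpha+C/\sqrt d$.*

For small fixed $\varepsilon$, the two branches of the rate give the following sample sizes.

| Dimensions | Alternative | Necessary and sufficient $n$ |
|---|---|---|
| $p\asymp q$ | $I(X;Y)\ge\varepsilon d$ | $d^{\Theta(1/\sqrt\varepsilon)}$ |
| $q$ fixed | $I(X;Y)\ge\varepsilon$ | $d^{\Theta(1/\varepsilon)}$ |

## 4. Conclusion

Distance covariance loses nonlinear dependence in small samples. Under weak dependence, however, it becomes omnibus at exactly the growth rate where any test can. Under Assumption D2 it also attains the minimax separation rate for every ratio of $p$ to $q$.

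The optimality is up to constant factors in the separation, which correspond to fixed powers of $n$. A test designed for a particular alternative, such as a marginal aggregate, can therefore need far fewer observations. We do not claim that the rates in Theorem 2.1.1 are sharp. Our proofs do not cover median bandwidths or laws with exponential tails, and we leave open whether (1) holds for all isotropic log-concave laws.

## Appendix A: Technical Details

### A.1. Two Lemmas

Let $Z\sim\mu$ be stable, and let $Z_s=Z+B_s$ for an independent Brownian motion $B$. The case $t=0$ of stability shows that $\mu$ is sub-Gaussian, and that

$$E|Z-EZ|^{2m}\le\{C(d+m)\}^m.\tag{A.1}$$

Write $e^{-V_s}$ for the density of $\mu_s$. Since $\nabla^2V_s=\mathbf I/s-\operatorname{cov}(Z\mid Z_s)/s^2$, we have $\nabla^2V_s\succeq(w'/w)(s)\mathbf I$ with $w(s)=se^{K/s}$. For strongly log-concave $\mu$ the same holds with $w(s)=K+s$, and we then use this choice.

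Put $\omega(s)=w(s)^2\int_s^\infty w^{-2}$. In the two cases $\omega(s)$ equals $s^2(e^{2K/s}-1)/(2K)$ and $K+s$. In both, $s\le w\le\omega$, the ratio $\omega(s)/s$ decreases, and $\omega'=2\omega w'/w-1$.

Fix $s>0$; under D2 we also allow $s=0$. Let $f$ be a locally Lipschitz vector valued function with $f$ and $\nabla f$ of polynomial growth. For $u\ge s$, define its *flow*

$$f_u(y)=E[f(Z_s)\mid Z_u=y].$$

Norms and inner products of functions at time $u$ are taken in $L^2(\mu_u)$, and $\Pi$ denotes the orthogonal projection onto $\mathcal P_k$ in that space. Set

$$L_u=\Delta-\nabla V_u\cdot\nabla,\qquad \ell(u)=\|L_uf_u\|,\qquad e_k(u)=\|f_u-\Pi f_u\|.$$

**Lemma 1.** *We have $\int_s^\infty\|\nabla f_u\|^2du=\|f-Ef\|^2$, and*

$$\int_s^\infty w\ell^2\,du\le w(s)\|\nabla f\|^2,\tag{A.2}$$

$$\int_s^\infty\big(\omega(u)\|\nabla^2f_u\|^2+\|\nabla f_u\|^2\big)du\le\omega(s)\|\nabla f\|^2.\tag{A.3}$$

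*If $k\ge0$ and $f\perp\mathcal P_k$, then*

$$\|f_u\|\le\|f\|\exp\Big(-\frac{k+1}2\int_s^u\frac1w\Big).\tag{A.4}$$

*For general $f$,*

$$e_k(u)\le\int_u^\infty\ell(r)\exp\Big(-\frac{k+1}2\int_u^r\frac1w\Big)dr.\tag{A.5}$$

*In particular, under Assumption D2 and for $k\ge1$,*

$$e_k(0)^2\le K\|\nabla f\|^2/k.\tag{A.6}$$

*Proof.* The Gaussian likelihood decreases with distance, so $E[|Z_s-y|^m\mid Z_u=y]\le E|Z_s-y|^m$. Hence all derivatives of $f_u$ and $V_u$ grow at most polynomially, locally uniformly in $u>s$. As $e^{-V_u}$ has Gaussian tails, the differentiations and integrations by parts below are valid.

Both $e^{-V_u}$ and $f_ue^{-V_u}$ solve the heat equation, so $\partial_uf_u=\frac12\Delta f_u-\nabla V_u\cdot\nabla f_u$. For two flows this gives

$$\frac d{du}\langle f_u,g_u\rangle=-\langle\nabla f_u,\nabla g_u\rangle=\langle L_uf_u,g_u\rangle.\tag{A.7}$$

Let $D=\|\nabla f_u\|^2$ and $H=\int\nabla^2V_u(\nabla f_u,\nabla f_u)\,d\mu_u$, so that $H\ge(w'/w)D$. The same equation and Bochner's formula give

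$$D'=-\|\nabla^2f_u\|^2-2H=-\ell^2-H.$$

Thus $(wD)'\le-w\ell^2$ and $(\omega D)'\le-\omega\|\nabla^2f_u\|^2-D$.

To integrate from $s$, put $t=u-s$ and choose $M$ with $\nabla^2V_s\succeq-M\mathbf I$. For small $t$, the law of $Z_s$ given $Z_u$ has Poincaré constant at most $t/(1-Mt)$. Since $\nabla f_u=\operatorname{cov}(f(Z_s),Z_s\mid Z_u)/t$, we get $D(u)\le(1-Mt)^{-2}\|\nabla f\|^2$. This proves (A.2) and (A.3).

Now let $0\ne f\perp\mathcal P_k$. Then $N(u)=\|f_u\|^2$ is positive, because Gaussian convolution is injective. Put $\Lambda=D/N=-N'/N$. Since $D^2\le\ell^2N$, we have $\Lambda'\le-(w'/w)\Lambda$, so $w\Lambda$ is nonincreasing.

We may assume that $\mu$ is centered. Let $U,U'$ be independent with law $\mu_s$. By Jensen's inequality, the density of $\mu_u$ with respect to $N(0,t\mathbf I)$ is at least $e^{-E|U|^2/(2t)}$. Therefore

$$N(u)\le e^{E|U|^2/(2t)}\,E\big[f(U)\cdot f(U')\,e^{U\cdot U'/t}\big]=O(u^{-k-1})\qquad(u\to\infty).$$

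Here the Taylor terms of order at most $k$ vanish by orthogonality, and the remainder is integrable for large $t$ because $U$ is sub-Gaussian.

If $w\Lambda=k'<k+1$ at some time $u_1$, then monotonicity and $w(u)\ge u$ would give $N(u)\ge N(u_1)(u_1/u)^{k'}$ for $u>u_1$, a contradiction. So $\Lambda\ge(k+1)/w$ everywhere, which is (A.4).

By martingale convergence, $f_u(Z_u)\to f(Z_s)$ in $L^2$ as $u\downarrow s$. The first identity of the lemma thus follows from (A.7) and the case $k=0$ of (A.4). For (A.5), start the flow of $g=f_u-\Pi f_u$ at time $u$. Then

$$\|g\|^2=\langle f_u,g\rangle=-\int_u^\infty\langle L_rf_r,g_r\rangle\,dr,$$

and we apply (A.4) to $g$. Finally, (A.6) follows from (A.5), the Cauchy-Schwarz inequality and (A.2) with $w(u)=K+u$. ∎

Set $\sigma=d^{-3}$ and $\eta=d^{-8}$.

**Lemma 2.** *(i) For any law $\mu$ and $P\in\mathcal P_k$, we have $\int|\nabla P|^2d\mu_s\le(k/s)\int|P|^2d\mu_s$.*

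*(ii) There is $A_0=A_0(K)$ with the following property. Let $\mu$ be centered and stable, $1\le k\le d$ and $\Delta_{2k}(\mu,\nu)\le d^{-A_0k}$. Then for every Gaussian law $\pi$, possibly degenerate, and every $P\in\mathcal P_k$,*

$$\Big|\int|P|^2\,d(\mu_\sigma*\pi-\nu_\sigma*\pi)\Big|\le\eta\int|P|^2\,d(\mu_\sigma*\pi).$$

*Proof.* For (i), condition on $Z$ and expand in Hermite polynomials.

For (ii), translation invariance of $\mathcal P_k$ lets us drop $\pi$. Let $P$ be scalar with $\int P^2d\mu_\sigma=1$. By Markov's inequality there is $z$ with $|z|^2\le3Kd$ and $EP(z+B_\sigma)^2\le3$. So $P(y)$ is a combination of at most $(d+1)^k$ normalized Hermite polynomials in $(y-z)/\sqrt\sigma$, with coefficients bounded by $\sqrt3$.

The formula $He_j(t)=E(t+iG)^j$, with $G\sim N(0,1)$, bounds the sum of the absolute monomial coefficients of each of these by $\{(1+|z|)/\sqrt\sigma+\sqrt k\}^k$. The corresponding sum for $P^2$ is therefore at most $d^{Ck}$. Also,

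$$\Delta_{2k}(\mu_\sigma,\nu_\sigma)\le(1+\sqrt{2k})^{2k}\Delta_{2k}(\mu,\nu).$$

Taking $A_0$ large completes the proof. ∎

By polarization, (ii) also compares inner products on $\mathcal P_k$. Minimizing over additive constants gives the same relative comparison for variances, and hence for covariances.

### A.2. Proof of Theorem 2.1.1

Fix $s_0\ge\sigma$ and put $a=\omega(s_0)/s_0$, so that $u\le w(u)\le au$ for $u\ge s_0$. A prime marks an object built from $\nu$ in place of $\mu$.

Let $s_0\le s<u$. For a polynomial $P\in\mathcal P_k$ at time $s$, define its projected flow $G_uP=\Pi P_u$. The heat operator $T=e^{(u-s)\Delta/2}$ preserves $\mathcal P_k$, and $\langle f_u,Q\rangle=\langle f,TQ\rangle$ for $Q\in\mathcal P_k$. Hence

$$\Pi f_u=G_u\Pi f.\tag{A.8}$$

*Step 1: the projected flow approximates gradients.* By (A.5),

$$e_k(u)\le u\int_1^\infty\ell(ut)\,t^{-(k+1)/(2a)}dt.$$

Minkowski's inequality and (A.2) give, for every degree $k\ge1$,

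$$\Big(\int_s^\infty e_k(u)^2\,\frac{du}u\Big)^{1/2}\le\frac{2a}k\Big(\int_s^\infty r\ell(r)^2dr\Big)^{1/2}\le\frac{2a}k\sqrt{\omega(s)}\,\|\nabla f\|.$$

Write $f_u-\Pi f_u$ as the sum over $i\ge0$ of the differences between the projections of degrees $2^{i+1}k$ and $2^ik$. By Lemma 2(i), the gradient of the $i$th term has norm at most $(2^{i+1}k/u)^{1/2}e_{2^ik}(u)$. Summing over $i$, we obtain

$$\int_s^\infty\|\nabla f_u-\nabla\Pi f_u\|^2du\le\frac{100a^2}k\,\omega(s)\|\nabla f\|^2.\tag{A.9}$$

*Step 2: the projected flow does not amplify errors.* Differentiate $\langle G_uP,Q\rangle=\langle P,TQ\rangle$ in $u$, and then set $Q=G_uP$. This gives

$$\langle\partial_uG_uP,Q\rangle+\tfrac12\int\Delta|Q|^2d\mu_u=\tfrac12\langle Q,\Delta Q\rangle.$$

It follows that $\frac d{du}\|G_uP\|^2=-\|\nabla G_uP\|^2$. Since $G_u$ preserves means,

$$\int_s^\infty\|\nabla G_uP\|^2du\le\|P\|^2-|EP|^2.\tag{A.10}$$

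*Step 3: the two projected flows are close.* Let $\operatorname{sd}$ denote the norm after centering, and put $\kappa=(s/u)^{1/(2a)}$. By (A.4) with $k=0$, the flow multiplies $\operatorname{sd}$ by at most $\kappa$, under either law. By duality the same holds for $T$. For $Q\in\mathcal P_k$,

$$\operatorname{cov}(G'_uP-G_uP,Q)=(\operatorname{cov}-\operatorname{cov}')(G'_uP,Q)+(\operatorname{cov}'-\operatorname{cov})(P,TQ).$$

Lemma 2(ii) bounds the right side by $C\eta\kappa\operatorname{sd}(P)\operatorname{sd}(Q)$. Take $Q=G'_uP-G_uP$ and apply Lemma 2(i) to $Q-EQ$. Since $\int_s^\infty\kappa^2du/u=a$,

$$\int_s^\infty\|\nabla(G_u-G'_u)P\|^2du\le C\eta^2ak\operatorname{sd}(P)^2.\tag{A.11}$$

*Step 4: iteration.* Let $F^0(z)=z$ at time $s_0$. For $s_0<s_1<\dots<s_j$, define $F^j$ at time $s_j$ as the gradient of the flow of $F^{j-1}$ from $s_{j-1}$ to $s_j$. From now on, squared norms at level $j$ are also integrated over $s_1<\dots<s_j$. Put

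$$m_j=EF^j(Z_{s_j}),\qquad \mathcal E_j=\|\omega(s_j)^{1/2}\nabla F^j\|^2,\qquad\text{so that }\mathcal E_0=\omega(s_0)d.$$

Lemma 1 gives $\|F^{j+1}\|=\operatorname{sd}(F^j)\le\|F^j\|$ and $\mathcal E_{j+1}+\|F^{j+1}\|^2\le\mathcal E_j$. Thus, for $j\ge0$ and $N\ge1$,

$$\mathcal E_j\le\mathcal E_0,\qquad \operatorname{sd}(F^j)^2\le\mathcal E_0,\qquad \|F^N\|^2\le\mathcal E_0/N.\tag{A.12}$$

The same bounds hold for $\nu$.

Consider the polynomials $Q^j=\Pi F^j-\Pi'F'^j$, for which $Q^0=0$. By (A.8),

$$\Pi F^{j+1}=\nabla G_u\Pi F^j+\Pi(\nabla F^j_u-\nabla\Pi F^j_u),\qquad u=s_{j+1}.$$

Subtract the corresponding identity for $\nu$. By (A.9), (A.11), (A.12) and Lemma 2(ii),

$$\|Q^{j+1}-\nabla G_uQ^j\|\le\zeta:=Ca\sqrt{\mathcal E_0/k}.$$

Writing $b_j=\|EQ^j\|$, we get from (A.10) that

$$\|Q^{j+1}\|\le(\|Q^j\|^2-b_j^2)^{1/2}+\zeta.$$

Hence $\|Q^j\|\le j\zeta$ and $b_j^2\le\|Q^j\|^2-\|Q^{j+1}\|^2+(2j+1)\zeta^2$. Summing gives $\sum_{j<N}b_j^2\le N^2\zeta^2$. Moreover,

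$$m_j-m'_j=EQ^j+(E-E')\Pi'F'^j,$$

and the last term has norm at most $C\eta\sqrt{\mathcal E_0}\le\zeta$. Therefore

$$\sum_{j<N}\|m_j-m_j'\|^2\le4N^2\zeta^2.\tag{A.13}$$

*Step 5: the coupling.* The process $\Theta_t=tZ_{1/t}$ equals $tZ$ plus a Brownian motion. By the innovation theorem it solves

$$d\Theta_t=\operatorname{mean}(\mu_{t,\Theta_t})\,dt+d\bar B_t,\qquad\Theta_0=0,$$

for a Brownian motion $\bar B$. Stability makes the drift $K$-Lipschitz, so the solution is strong and unique. We couple the processes for $\mu$ and $\nu$ by using the same $\bar B$.

For a flow started at $s$, the process $f_{1/t}(Z_{1/t})$ is a martingale in $t$. Itô's formula gives

$$f(Z_s)=Ef+\int_0^{1/s}t^{-1}\nabla f_{1/t}(Z_{1/t})\,d\bar B_t.$$

The Itô isometry then yields

$$E|f(Z_s)-f'(Z'_s)|^2=|Ef-E'f'|^2+\int_s^\infty E|\nabla f_u(Z_u)-\nabla f'_u(Z'_u)|^2du.$$

Apply this identity $N$ times, starting from $F^0$. By (A.12) and (A.13),

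$$E|Z_{s_0}-Z'_{s_0}|^2\le4N^2\zeta^2+4\mathcal E_0/N.$$

Since $W_2^2(\mu,\mu_{s_0})\le s_0d$, and likewise for $\nu$,

$$W_2^2(\mu,\nu)/d\le8s_0+C\omega(s_0)\big(N^2a^2/k+1/N\big).$$

Take $N=\lceil k^{1/5}\rceil$. In the stable case choose $s_0=20K/\log k$. Then $a\le k^{1/10}$, and the right side is at most $Cs_0$. In the strongly log-concave case choose $s_0=Kk^{-1/5}$. Then $a\le2k^{1/5}$ and $\omega(s_0)\le2K$, and the right side is at most $Ck^{-1/5}$. ∎

### A.3. Proof of Proposition 2.1.1

Let $\delta=\mu-\nu$ and

$$H(a,b)=\iint e^{-a|x-x'|^2/2-b|y-y'|^2/2}\,\delta(dz)\,\delta(dz').$$

This is the mean of $|\hat\delta|^2$ under $N(0,\operatorname{diag}(a\mathbf I_p,b\mathbf I_q))$. Put $M^2=H(d^{-2},d^{-2})$. Comparing Gaussian densities gives $H(a,b)\ge e^{-1/2}M^2$ for $a,b\in[d^{-2},d^{-2}+d^{-3}]$. Now use

$$t=\int_0^\infty\frac{1-e^{-at^2/2}}{\sqrt{2\pi}\,a^{3/2}}\,da,\qquad e^{-t/d}=\int_0^\infty e^{-at^2/2}\,\frac{e^{-1/(2ad^2)}}{d\sqrt{2\pi}\,a^{3/2}}\,da.$$

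Both mixing measures give that interval mass at least $c/d$. The constant terms drop out because $\delta$ has total mass zero and, in case (ii), zero marginals. Hence $M^2\le Cd^2ED$ in case (i), and $M^2\le Cd^2R^2$ in case (ii).

In case (i), $1\ge ED\ge2|\operatorname{mean}(\nu)|-2\sqrt{2Kd}$. So in both cases (A.1) holds for the uncentered moments of $\mu$ and $\nu$.

Let $S=|z|^2/(2d^2)$. Expanding the Gaussian kernel gives

$$M^2=\sum_\beta\frac1{\beta!}\Big(\int(z/d)^\beta e^{-S}d\delta\Big)^2.\tag{A.14}$$

Take $m=\lceil(2A+5)k\rceil$ and $|\beta|\le2k$, and note that

$$0\le1-e^{-S}\sum_{j<m}S^j/j!\le S^m.$$

As a polynomial in $z/d$, the function $z^\beta\sum_{j<m}S^j/j!$ has degree at most $2k+2m$ and absolute coefficient sum at most $d^{2k+m}$. By (A.14) and (A.1), for large $d$,

$$\Big|\int z^\beta d\delta\Big|\le d^{2k+m}(2k+2m)^{k+m}M+2d^{3(k+m)/2-2m}.$$

The second term is at most $d^{-Ak}/2$. So is the first once $C_A$ is large. ∎

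### A.4. Proof of Proposition 2.2.1

The symmetric matrices with zero diagonal and zero row sums form the absolutely irreducible representation of the symmetric group indexed by $(n-2,2)$. Its dimension is $v$. By Schur orthogonality, $(R^*)^2$ has permutation mean $1/v$ when neither matrix vanishes. The permutation test therefore rejects whenever $R^*\ge(\alpha v)^{-1/2}$. The $t$ test rejects whenever $R^*\ge C/n$.

The statistic $R_n^2(\mathbf X,\mathbf Y)$ is an unbiased U-statistic of order four. By (A.1) its kernel has second moment at most $Cd^2$, so its variance is at most $Cd^2/n$. Thus it exceeds $n^{-1/4}/2$ outside an event of probability $Cd^2/\sqrt n$.

The nonnegative statistics $R_n^2(\mathbf X,\mathbf X)$ and $R_n^2(\mathbf Y,\mathbf Y)$ have means at most $Cd$. Both are below $\sqrt n$ outside an event of probability $Cd/\sqrt n$. On the remaining event $R^*\ge n^{-3/4}/2$, and both tests reject for large $n$. For bounded $n$ the claim is trivial. ∎

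### A.5. Proof of Theorem 2.2.1

Part (i) follows from Corollary 2.1.1 and Proposition 2.2.1, with $C'_\varepsilon=\max(4C_\varepsilon,6)$.

For (ii), a test may ignore observations, so we can assume $n=\lceil d^A\rceil$ with $A\ge1$. Theorem 3.2.1(ii), proved independently below, gives a law $\mu$ satisfying D2 with $I(X;Y)\ge c'd$ and power at most $\alpha+o(1)$. Here $c'>0$ does not depend on $d$ or on the test.

Let $\nu$ be the product of the marginals of $\mu$. As in Polyanskiy and Wu (2016), Gibbs' inequality and $\int|\nabla V|^2d\mu\le Kd$ give

$$I(X;Y)=h(\nu)-h(\mu)\le\int V\,d(\nu-\mu)\le\sqrt{Kd}\,W_2(\mu,\nu)+\tfrac K2W_2^2(\mu,\nu).$$

So $\mathcal W(X,Y)$ is bounded below, which proves (ii). For the final assertion, apply (ii) along a subsequence on which $\log n/\log d$ is bounded. ∎

### A.6. Proof of Theorem 3.1.1

The first claim compares conditional entropies when $X$ is empty and $Y=Z$, so we begin by treating the two claims together.

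Replace $\mu,\nu$ by $\mu_\sigma,\nu_\sigma$. This does not decrease $h_\nu(Y\mid X)$. By de Bruijn's identity it increases $h_\mu(Y\mid X)$ by at most $\sigma Kd/2\le Cd^{-2}$. Assumption D2 still holds with $K+1$, which we rename $K$.

Let $e^{-\Psi_u}$ be the density of $(X,Y+B_u)$ under $\mu$, and put $J_\mu(u)=E|\nabla_y\Psi_u|^2\le Kd$. Define $J_\nu(u)$ in the same way. Let $P$ be the projection of $\nabla_y\Psi_u$ onto $\mathcal P_k$, and let $e(u)$ be the norm of the residual. Integration by parts gives

$$J_\nu(u)\ge E_\nu[2\operatorname{div}_yP-|P|^2],\qquad J_\mu(u)-e(u)^2=E_\mu[2\operatorname{div}_yP-|P|^2].$$

By Lemma 2, the two right sides differ by at most $C\eta d^3=Cd^{-5}$.

At time $u=d^3$, the conditional entropy under $\mu$ is at least $h(B_u)$. Under $\nu$ it is at most $h(B_u)+E_\nu|Y|^2/(2u)$. Integrating de Bruijn's identity over $[0,d^3]$, we obtain

$$h_\nu(Y\mid X)-h_\mu(Y\mid X)\le\frac12\int_0^\infty e(u)^2du+Cd^{-2}.$$

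Since $k\le d$, the last term is negligible in both claims. It remains to bound the integral. Write $w=K+u$.

*Joint entropy.* Here $\Psi_u=V_u$. Let $f(z)=z-K\nabla V(z)$, so that $\|\nabla f\|^2\le K^4d$. We have

$$E[\nabla V(Z)\mid Z_u=y]=\nabla V_u(y),\qquad E[Z\mid Z_u=y]=y-u\nabla V_u(y).$$

Thus $f_u(y)=y-w\nabla V_u(y)$ and $e(u)=e_k(u)/w$. By (A.5),

$$e(u)\le\int_1^\infty\ell(tw-K)\,t^{-(k+1)/2}dt.$$

Minkowski's inequality and (A.2) give $\int e^2\le4k^{-2}\int\ell^2\le4K^4d/k^2$.

*Conditional entropy.* Curvature bounds propagate under Gaussian convolution as they do for Gaussian laws [Brascamp and Lieb (1976), Theorem 4.3]. Here this means

$$\operatorname{diag}(K^{-1}\mathbf I_p,\,w^{-1}\mathbf I_q)\preceq\nabla^2\Psi_u\preceq\operatorname{diag}(K\mathbf I_p,\,(K^{-1}+u)^{-1}\mathbf I_q).$$

Let $\mathbf M$ be the Hessian minus its lower bound. Then $0\preceq\mathbf M\preceq\operatorname{diag}(K\mathbf I_p,K^3w^{-2}\mathbf I_q)$, so

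$$|\mathbf M_{yx}|^2\le qK^4/w^2,\qquad|\mathbf M_{yy}|^2\le qK^6/w^4.$$

In the variables $(x/\sqrt K,y/\sqrt w)$, the law satisfies D2 with constant $K^2$. Apply (A.6) in these variables to $\nabla_y\Psi_u-y/w$. This gives

$$e(u)^2\le\frac{K^2}k\,E\big[K|\mathbf M_{yx}|^2+w|\mathbf M_{yy}|^2\big]\le\frac{Cq}{kw^2},$$

whose integral is at most $Cq/k$. ∎

### A.7. Proof of Theorem 3.2.1

Assume $q\le p$.

**(i)** Under D2 we have $h(Y)\le\frac q2\log(2\pi eK)$, and Stam's inequality gives $h(Y\mid X)\ge\frac q2\log(2\pi e/K)$. So $I(X;Y)\le q\log K$. If $\lambda$ is bounded by a constant, the alternative is therefore empty for large $C$.

Otherwise we may assume $n\ge d^6$ and $k=\lfloor c\lambda\rfloor\ge1$, with $c$ small. By Corollary 3.1.1, $I(X;Y)\ge Cr_{n,p,q}$ forces $R^2(X,Y)\ge n^{-1/4}$. Proposition 2.2.1 applies.

**(ii)** Let $k=\lceil12\lambda/(1-\theta)\rceil$. For large $d$ we have $2k/p\le d^{-(1-\theta)/2}$, and hence $(2k/p)^{k/2}\le n^{-3}$. For a small constant $\epsilon=\epsilon(K)$, set

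$$b=\min\{1,p/(qk)\},\qquad\xi=(bk)^{-1/2}\le1,\qquad\tau=\epsilon^2b^2\xi^2q=\epsilon^2\min\{q/k,\,p/k^2\}.$$

Thus $\tau\asymp r_{n,p,q}$ and $\tau\ge\epsilon^2/p$.

Let $J_1,\dots,J_q$ be independent standard Gaussian tensors in $(\mathbb R^p)^{\otimes k}$, and put $F_j(x)=\langle J_j,(x/|x|)^{\otimes k}\rangle$. Write $\gamma$ for standard Gaussian measure in any dimension. Define the probability law $P_J=e^U\gamma$, where

$$U(x,y)=\sum_{j=1}^q\log\{1+\epsilon b\sin(\xi F_j(x))\sin y_j\}.$$

Under $P_J$ we have $X\sim\gamma$. If $\rho$ is the cosine of the angle between $x$ and $x'$, then $F_j(x)$ and $F_j(x')$ are standard normal with correlation $\rho^k$. For independent $x,x'\sim\gamma$,

$$E\rho^{2m}\le(2m-1)!!/p^m.\tag{A.15}$$

*Step 1: the mixture is undetectable.* Given $X_1,\dots,X_n$, the vectors $(F_j(X_i))_{i\le n}$, $j\le q$, are independent $N(0,\boldsymbol\Sigma)$. By (A.15), $E|\boldsymbol\Sigma-\mathbf I|^2\le n^2(2k/p)^k$.

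By Pinsker's inequality, replacing $\boldsymbol\Sigma$ by $\mathbf I$ costs at most $2\sqrt q\,|\boldsymbol\Sigma-\mathbf I|$ in total variation. After this replacement the sines are independent and centered, so the sample is exactly standard Gaussian. The power of the test at $P_J$, averaged over $J$, is therefore at most $\alpha+2/d$.

*Step 2: curvature at typical points.* Let $|x|\ge\sqrt p/4$ and $|v|=1$, and let $\varrho(s,t)$ be the cosine of the angle between $x+sv$ and $x+tv$. At the origin $\varrho=1$, its first derivatives vanish, and its derivatives of order $i\le6$ are $O(p^{-i/2})$. The chain rule gives

$$\operatorname{var}(\partial_v^mF_j(x))=\partial_s^m\partial_t^m\varrho^k\big|_{s=t=0}\le C(k/p)^m,\qquad m\le3.\tag{A.16}$$

Put $r=\frac14\sqrt{p/k}$. Call $x$ *good* if $|x|\ge\sqrt p/2$ and

$$|\partial_v^mF(x')|\le C\sqrt p\,(k/p)^{m/2}\quad\text{for all }|x'-x|\le r,\ |v|=1,\ m=1,2.$$

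Fix $x$ with $|x|\ge\sqrt p/2$, and consider the Gaussian process $(p/k)^{m/2}\,e\cdot\partial_v^mF(x')$ with $e$ a unit vector in $\mathbb R^q$. It has bounded variance. By (A.16) and polarization, it is $C$-Lipschitz in $L^2$ as a function of $((x'-x)/r,v,e)$, which ranges over a bounded set in dimension at most $3p$. Dudley's bound and Gaussian concentration show that $x$ is good with probability at least $1-2e^{-p}$.

Let $G=\{(x,y):x\text{ is good}\}$. Since $\gamma(|x|<\sqrt p/2)\le e^{-p/4}$, Markov's inequality shows that

$$\gamma(G^c)\le e^{-p/8}\tag{A.17}$$

with probability at least $1-2e^{-p/8}$ over $J$.

Within distance $r$ of $G$, the chain rule gives

$$\|\nabla^2U\|_{\rm op}\le C\epsilon b\big(\xi^2k+1+\xi k\sqrt{q/p}\big)\le C\epsilon,\qquad|\nabla U|\le C\epsilon b\sqrt q\,(\xi\sqrt k+1)\le C\epsilon r.$$

Also $|U|\le C\epsilon bq\le C\epsilon r^2$ wherever $U$ is defined. Let $T_z$ be the first order Taylor polynomial of $U$ at $z$. Treating $|z'-z|\le r$ and $|z'-z|>r$ separately, we find, with $M=C\epsilon$,

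$$|U(z')-T_z(z')|\le\tfrac M2|z'-z|^2\qquad\text{for }z\in G\text{ and all }z'\text{ with }x'\ne0.\tag{A.18}$$

*Step 3: modification outside $G$.* We use the extension theorem of Wells (1973); see Azagra, Le Gruyer and Mudarra (2018, Section 3). It can be stated as follows. Suppose that affine maps $(T_z)_{z\in G}$ satisfy

$$T_z(u)-T_{z'}(u)\le\tfrac M2(|u-z|^2+|u-z'|^2)\qquad\text{for all }z,z'\in G,\ u\in\mathbb R^d.$$

Then there is $\widetilde U$ on $\mathbb R^d$ with $M$-Lipschitz gradient whose first order Taylor polynomial at each $z\in G$ is $T_z$. (Optimizing over $u$ gives the form of the condition used in these references.)

The hypothesis follows from (A.18) and continuity. Let $\widetilde P_J\propto e^{\widetilde U}\gamma$, and take $\epsilon$ so small that $M\le\min(1/8,1-1/K)$. Then $\widetilde P_J$ satisfies D2.

By (A.18), $\widetilde U\le U+M\operatorname{dist}(\cdot,G)^2$. Under (A.17), Gaussian isoperimetry gives $\int e^{2M\operatorname{dist}(\cdot,G)^2}d\gamma\le2$. For small $\epsilon$, the Cauchy-Schwarz inequality then yields

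$$\int_{G^c}(e^U+e^{\widetilde U})\,d\gamma\le Ce^{C\epsilon p-p/16}\le Ce^{-p/20}.$$

As $U=\widetilde U$ on $G$, the $n$-fold products of $P_J$ and $\widetilde P_J$ differ in total variation by at most $Cne^{-p/20}\le1/d$.

*Step 4: the mutual information.* We use Gebelein's inequality, which says that functions of two jointly normal variables have correlation at most that of the variables, in absolute value.

Put $A_j=\int\sin^2(\xi F_j)\,d\gamma$. Then $EA_j=(1-e^{-2\xi^2})/2\ge\xi^2/3$, and $\operatorname{var}(A_j)\le3\xi^4E|\rho|^k\le3\xi^4/p$.

Let $\chi^2$ be the chi-square divergence from $\gamma$ of the $Y$-marginal of $P_J$. Integrating over $y$ and using the independence of the $J_j$, we get

$$E(1+\chi^2)\le E\big(1+\epsilon^2b^2\xi^2|\rho|^k\big)^q\le Ee^{\tau\rho^2}\le(1-2\tau/p)^{-1/2}\le1+2\tau/p.$$

So with probability at least $1-C/\sqrt p$, the tensors satisfy (A.17) together with

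$$\sum_jA_j\ge q\xi^2/4,\qquad\chi^2\le\tau/\sqrt p.$$

Fix such a $J$, and let $Q=P_J(\cdot\mid G)=\widetilde P_J(\cdot\mid G)$. The event $G$ depends on $X$ only, so

$$I_{\widetilde P_J}(X;Y)\ge\widetilde P_J(G)\,I_Q(X;Y)\ge\tfrac12I_Q(X;Y),$$

where

$$I_Q(X;Y)=E_Q\,\mathrm{KL}(Q_{Y|X}\|\gamma)-\mathrm{KL}(Q_Y\|\gamma).$$

By Pinsker's inequality in each coordinate, the first term is at least $c\epsilon^2b^2(\sum_jA_j-qe^{-p/8})\ge c\tau$. The second is at most

$$\log(1+\chi^2)-2\log\gamma(G)\le\tau/\sqrt p+4e^{-p/8}=o(\tau).$$

Hence $I_{\widetilde P_J}(X;Y)\ge c\tau$.

By Step 1, at least one of these $J$ gives power at most $(\alpha+2/d)/(1-C/\sqrt p)$ at $P_J$. By Step 3, the power at $\widetilde P_J$ is then at most $\alpha+C/\sqrt d$. ∎
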